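\documentclass{amsart}
\usepackage{amssymb}

\title[Maximal eigenvalues and ranks of extremal metrics]{Maximal eigenvalues and ranks of extremal metrics on the Klein bottle and other surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\DeclareMathOperator{\Area}{Area}
\newcommand{\ii}{\mathrm{i}}

\begin{document}

\begin{abstract}
Lapointe found the ranks of the Laplace eigenvalues for which the bipolar Lawson tori and Klein bottles are extremal. We study the underlying maximization problem for all ranks and all metrics. On every closed surface $M$ we prove
\[
\lambda_k(M,g)\Area(M,g)\le 8\pi(k+1)-4\pi\chi(M),\qquad k\ge1,
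\]
with the following consequences.
\begin{enumerate}
\item On the Klein bottle the supremum of $\lambda_k\Area$ is $8\pi(k+1)$ for every $k\ge2$, and no smooth metric attains it.
\item On the connected sum of $h$ projective planes the supremum is $8\pi k+4\pi h$ for every $k\ge h$.
\item The extremal eigenvalue of any minimal torus or Klein bottle in a unit sphere has rank at least $\lfloor \Area/4\pi\rfloor$. Equality holds for infinitely many tori.
\end{enumerate}
On the torus our bound exceeds the value conjectured by Kao, Lai and Osting by less than $4.68$, for every $k$. The test functions come from maps to $\mathbb S^4$ defined by holomorphic sections on the orientation cover.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Extremal and maximal metrics for eigenvalues}
Throughout the paper $M$ is a closed connected surface, $g$ is a smooth metric on $M$, and $\Delta$ is the nonnegative Laplacian of $g$. We list its eigenvalues with multiplicity,
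\[
0=\lambda_0(M,g)<\lambda_1(M,g)\le\lambda_2(M,g)\le\dots,
\]
and put $\Lambda_k(M,g)=\lambda_k(M,g)\Area(M,g)$. As far as we know, the supremum of $\Lambda_k$ over all metrics has been found only in the following cases.
\begin{enumerate}
\item $\sup\Lambda_k(\mathbb S^2,g)=8\pi k$ for all $k$ (\cite{He}, \cite{KNPP}).
\item $\sup\Lambda_k(\mathbb RP^2,g)=4\pi(2k+1)$ for all $k$ (\cite{LY}, \cite{K21}).
\item $\sup\Lambda_1(\mathbb T^2,g)=8\pi^2/\sqrt3$ (\cite{Na}), and $\sup\Lambda_2(\mathbb T^2,g)=8\pi^2/\sqrt3+8\pi$ (the recent preprint \cite{Pi}).
\item On the Klein bottle, $\sup\Lambda_1(\mathbb K,g)=12\pi E(2\sqrt2/3)\approx13.365\pi$, where $E$ is the complete elliptic integral of the second kind (\cite{JNP}, \cite{EGJ}, \cite{CKM}).
\item On the orientable surface of genus two, $\sup\Lambda_1=16\pi$ (\cite{NS}).
\end{enumerate}
On an orientable surface of genus $\gamma$, Korevaar \cite{Ko} proved $\Lambda_k\le C(\gamma+1)k$ and Hassannezhad \cite{Ha} proved $\Lambda_k\le C(\gamma+k)$, with universal but non-sharp constants. The explicit bounds of \cite{KNPP2} give $16\pi k$ on the torus and $32\pi k$ on the Klein bottle.

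Critical points of $\Lambda_k$, called extremal metrics, come from minimal surfaces. If $M$ is minimally immersed in a unit sphere, then $2$ is an eigenvalue of the induced metric. We call the least $k$ with $\lambda_k=2$ the \emph{rank} of the immersion. The induced metric is extremal for this $\Lambda_k$ (\cite{EI}, \cite{La}). Lapointe \cite{La} showed that the bipolar Lawson surface $\tilde\tau_{r,m}$ is a torus of rank $4r-2$ if $rm$ is even, a torus of rank $2r-2$ if $rm\equiv1 \bmod 4$, and a Klein bottle of rank $r-2$ if $rm\equiv3\bmod4$. The maximum in (4) is attained on $\tilde\tau_{3,1}$.

Ranks were then computed for Lawson surfaces, Otsuki tori, bipolar Otsuki tori and generalized Lawson surfaces (\cite{P12}, \cite{P13}, \cite{K14}, \cite{P15}). Karpukhin \cite{K13} and Causley \cite{Cau} checked, family by family, that none of these metrics is maximal for an eigenvalue of rank $k\ge2$. This leaves two questions. What is the supremum? And what can be said about the rank of an arbitrary minimal torus or Klein bottle?

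\subsection{The suprema of higher eigenvalues}
\begin{theorem}\label{thm1}
For every $M$, every $g$ and every $k\ge1$,
\begin{equation}\label{main}
\Lambda_k(M,g)\le 8\pi(k+1)-4\pi\chi(M).
\end{equation}
If $\chi(M)\le0$, the inequality is strict.
\end{theorem}

For $\mathbb S^2$ and $\mathbb RP^2$ these are the known sharp bounds (1) and (2). The constant is also optimal on every other non-orientable surface, once $k$ is large enough. Let $N_h$ be the connected sum of $h$ projective planes, so that $N_2=\mathbb K$.

\begin{theorem}\label{thm2}
For all $k\ge h\ge1$,
\[
\sup_g\Lambda_k(N_h,g)=8\pi k+4\pi h .
\]
The supremum is approached by metrics degenerating to $h$ round projective planes and $k-h$ round spheres. If $h\ge2$, no smooth metric attains it. In particular,
\[
\sup_g\Lambda_k(\mathbb K,g)=8\pi(k+1)\qquad\text{for all }k\ge2 .
\]
\end{theorem}

Together with (4), this gives the supremum of every eigenvalue on the Klein bottle. For $k\ge2$ no extremal metric is maximal, and attaching $k-1$ spheres to $\tilde\tau_{3,1}$ is not optimal either. On orientable surfaces we obtain the supremum up to an error independent of $k$.

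\begin{cor}\label{cor1}
If $M$ is orientable of genus $\gamma\ge1$ and $k\ge\gamma$, then
\[
8\pi(k-\gamma)+\frac{8\pi^2}{\sqrt3}\,\gamma\ \le\ \sup_g\Lambda_k(M,g)\ \le\ 8\pi(k+\gamma).
\]
The two sides differ by less than $4.68\,\gamma$.
\end{cor}

\noindent{\bf Remark.} Kao, Lai and Osting \cite{KLO} conjectured that on the torus the lower bound is exact. We do not prove this, and it remains open for $k\ge3$.

\subsection{The rank of the extremal eigenvalue}
\begin{theorem}\label{thm3}
Let $M$ be minimally immersed in a unit sphere of any dimension, with rank $k$. Then
\[
k\ \ge\ \frac{\Area(M)}{4\pi}+\frac{\chi(M)}2-1 .
\]
If $M$ is a torus or a Klein bottle, then
\begin{equation}\label{rank}
k\ \ge\ \left\lfloor\frac{\Area(M)}{4\pi}\right\rfloor .
\end{equation}
Equality holds in \eqref{rank} for $\tilde\tau_{3,1}$ and for minimal tori of every odd rank.
\end{theorem}

For bipolar surfaces the Euler characteristic cancels.

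\begin{cor}\label{cor2}
Let $M\to\mathbb S^3$ be a minimal immersion of a closed orientable surface, of area $A$. The rank of the bipolar immersion $M\to\mathbb S^5$, which equals the Morse index of $M$ in $\mathbb S^3$, is at least $A/2\pi-1$.
\end{cor}

All the upper bounds on eigenvalues follow from one inequality for Schr\"odinger operators. Let $V$ be a smooth real function on $M$, of arbitrary sign, and let $\mu_0(V)<\mu_1(V)\le\dots$ be the eigenvalues of $\Delta-V$.

\begin{theorem}\label{thm4}
For every $k\ge1$,
\[
\mu_k(V)\Area(M,g)+\int_MV\,dv_g\ \le\ 8\pi(k+1)-4\pi\chi(M),
\]
and the inequality is strict if $\chi(M)\le0$.
\end{theorem}

\subsection{Plan of the paper}
In section 2 we attach five functions on $M$ to each pair of holomorphic sections of a line bundle over the orientation cover, and we estimate their energy. In section 3 we prove the statement of linear algebra which allows us to make all five orthogonal to $k$ given eigenfunctions. It is a quaternionic analogue of a recent theorem of B.~Liu \cite{Liu}. The results stated above are proved in section 4. Section 5 relates the method to earlier ones and lists the cases left open.

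\section{Maps to $\mathbb S^4$ from holomorphic sections}

\subsection{Quaternionic line bundles}
Let $\Sigma\to M$ be the orientation double cover, with deck transformation $\sigma$. It has two components when $M$ is orientable. The lifted metric and the canonical orientation give $\Sigma$ a complex structure, for which $\sigma$ is an antiholomorphic isometry. We identify functions on $M$ with $\sigma$-invariant functions on $\Sigma$. The degree of a line bundle over $\Sigma$ is the sum of its degrees on the components.

\begin{definition}
A \emph{quaternionic line bundle} is a holomorphic line bundle $L\to\Sigma$ together with an antiholomorphic map $j:L\to L$ which covers $\sigma$, is antilinear on the fibres, and satisfies $j^2=-1$.
\end{definition}

The formula $(Js)(x)=j(s(\sigma x))$ defines an antilinear operator on sections. It preserves $H^0(\Sigma,L)$ and satisfies $J^2=-1$. Since $\chi(\Sigma)=2\chi(M)$, the Riemann--Roch theorem gives
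\begin{equation}\label{RR}
\dim_{\mathbb C}H^0(\Sigma,L)\ge\deg L+\chi(M).
\end{equation}
The next lemma is classical (see \cite{GH}). We include a proof.

\begin{lemma}\label{exist}
Quaternionic line bundles exist in every degree $d\equiv\chi(M)\bmod2$.
\end{lemma}
\begin{proof}
Choose $h$ disjoint one-sided circles in $M$ whose complement is connected and orientable, with $h=0$ if $M$ is orientable. Then $h\equiv\chi(M)\bmod 2$. The preimage of the complement has two components $\Sigma_\pm$, exchanged by $\sigma$. Disjoint M\"obius neighbourhoods of the circles lift to annuli with coordinates $(\theta,y)\in\mathbb R/2\pi\mathbb Z\times(-1,1)$, in which $\sigma(\theta,y)=(\theta+\pi,-y)$. Let $W_\pm$ be the union of $\Sigma_\pm$ with all the annuli.

Define a smooth line bundle by frames $e_\pm$ over $W_\pm$, with $e_-=e^{\ii\theta}e_+$ on each annulus. Put $Je_+=e_-$ and $Je_-=-e_+$. These rules agree on the annuli, because
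\[
J(e^{\ii\theta}e_+)=e^{-\ii(\theta+\pi)}e_-=-e_+ .
\]
Each annulus contributes $\pm1$ to the degree, so the degree is congruent to $h$ modulo $2$. The average of any connection and its pull-back by $j$ is a $j$-invariant connection. Its $(0,1)$-part is a holomorphic structure for which $j$ is antiholomorphic.

Finally, the bundle $\mathcal O(p+\sigma p)$ has degree $2$ and carries the antiholomorphic involution $f\mapsto\overline{f\circ\sigma}$. Tensoring with its integer powers gives the other degrees.
\end{proof}

We say that a Hermitian metric on $L$ is \emph{adapted} to a function $V\in C^\infty(M)$ if $j$ preserves the norm and
\begin{equation}\label{adapted}
2\Delta\log|e|^2=V
\end{equation}
for every local holomorphic frame $e$.

\begin{lemma}\label{metric}
If $\int_MV\,dv_g=4\pi\deg L$, then $L$ has a metric adapted to $V$.
\end{lemma}
\begin{proof}
By averaging, we find a metric $|\cdot|_0$ preserved by $j$. The function $V_0=2\Delta\log|e|_0^2$ does not depend on the frame, and it is $\sigma$-invariant because $|Je|_0=|e|_0\circ\sigma$. The first Chern form is $(8\pi)^{-1}V_0\,dv_g$. Hence $\int_\Sigma V_0=8\pi\deg L$, that is, $\int_MV_0=4\pi\deg L$. Solve $2\Delta w=V-V_0$ on $M$ and take $|\cdot|^2=e^w|\cdot|_0^2$.
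\end{proof}

\subsection{The test functions}
Fix a metric adapted to $V$. Let $\langle s,t\rangle$ be the pointwise Hermitian product, linear in $s$. It satisfies
\begin{equation}\label{Jsym}
\langle Js,Jt\rangle=\langle t,s\rangle\circ\sigma .
\end{equation}
For $s,t\in H^0(\Sigma,L)$ define real functions $\rho,u_1,\dots,u_5$ by
\begin{equation}\label{test}
\begin{aligned}
\rho&=|s|^2+|Js|^2+|t|^2+|Jt|^2,\\
u_1&=|s|^2+|Js|^2-|t|^2-|Jt|^2,\\
u_2+\ii u_3&=2\bigl(\langle s,t\rangle+\langle Jt,Js\rangle\bigr),\\
u_4+\ii u_5&=2\bigl(\langle s,Jt\rangle-\langle t,Js\rangle\bigr).
\end{aligned}
\end{equation}
By \eqref{Jsym} and $J^2=-1$ they are $\sigma$-invariant, so they are smooth functions on $M$. Write $u=(u_1,\dots,u_5)$.

\begin{prop}\label{energy}
We have $|u|=\rho$ and
\[
\int_M\bigl(|\nabla u|^2-V|u|^2\bigr)\,dv_g\le-2\int_M|\nabla\rho|^2\,dv_g .
\]
\end{prop}
\begin{proof}
Consider the Hopf map $P:\mathbb C^4\to\mathbb R\times\mathbb C^2=\mathbb R^5$,
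\[
P(z)=\bigl(|z_1|^2+|z_2|^2-|z_3|^2-|z_4|^2,\ 2(z_1\bar z_3+z_4\bar z_2),\ 2(z_1\bar z_4-z_3\bar z_2)\bigr).
\]
Expanding the squares gives $|P(z)|=|z|^2$. So for each unit vector $a\in\mathbb R^5$, the symmetric matrix of the real quadratic form $a\cdot P$ has norm at most $1$. It follows that
\begin{equation}\label{dP}
|dP_z(v)|\le2|z||v|\qquad(z,v\in\mathbb C^4).
\end{equation}

Fix $x\in\Sigma$. Choose a holomorphic frame $e$ near $x$ such that $\varphi=\log|e|^2$ satisfies $\varphi(x)=0$ and $d\varphi(x)=0$. This is achieved by multiplying any frame by the exponential of an affine function of a holomorphic coordinate. Write $(s,Js,t,Jt)=fe$, where $f$ is holomorphic with values in $\mathbb C^4$. Then
\[
u=e^\varphi P(f),\qquad\rho=e^\varphi|f|^2,
\]
so $|u|=\rho$. At the point $x$, inequality \eqref{dP} gives $|\nabla u|^2\le4\rho|\nabla f|^2$. Since $f$ is harmonic, \eqref{adapted} gives, again at $x$,
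\[
\Delta\rho=\rho\,\Delta\varphi-2|\nabla f|^2=\tfrac12V\rho-2|\nabla f|^2 .
\]
Eliminating $|\nabla f|^2$, we obtain
\[
|\nabla u|^2\le V\rho^2-2\rho\,\Delta\rho .
\]
This holds at every point, including the zeros of $\rho$. Integration over $M$ finishes the proof.
\end{proof}

Where $\rho\ne0$, the quotient $u/\rho$ is the composition of the holomorphic curve $[s:Js:t:Jt]$ in $\mathbb CP^3$ with the twistor projection to $\mathbb S^4$. We use $u$ itself, because the conditions for $u$ to be orthogonal to a given function are quadratic in $(s,t)$.

\section{Scalar compressions of quaternionic Hermitian forms}

\subsection{Statement}
Let $H$ be a complex vector space with an antilinear operator $J$ such that $J^2=-1$. A Hermitian form $T$ on $H$, linear in its first argument, is \emph{quaternionic} if $T(Js,Jt)=T(t,s)$ for all $s,t$.

\begin{theorem}\label{radon}
Let $k\ge1$ and $2k+2\le\dim_{\mathbb C}H<\infty$. Let $T_0,\dots,T_{k-1}$ be quaternionic Hermitian forms on $H$, with $T_0$ positive definite. Then there are nonzero $s,t\in H$ such that
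\begin{equation}\label{cond}
T_l(s,s)=T_l(t,t),\qquad T_l(s,t)=0,\qquad T_l(s,Jt)=0
\end{equation}
for $l=0,\dots,k-1$.
\end{theorem}

Equivalently, any $k-1$ Hermitian matrices of size $k+1$ over the quaternions have a common scalar compression of rank two. The corresponding statement over $\mathbb C$ is Theorem 1 of \cite{Liu}, proved there by a second variation argument. Our proof is topological and does not use that result.

Passing to a $J$-invariant subspace, we assume $\dim_{\mathbb C}H=2k+2$. Homology and cohomology are taken with coefficients in $\mathbb Z_2$.

\subsection{The variety of isotropic planes}
Let $G$ be the Grassmannian of complex $2$-planes in $H$. It has complex dimension $4k$, and $\mathbb Z_2$ acts on it by $\Pi\mapsto J\Pi$. The forms
\[
\omega_l(s,t)=T_l(s,Jt)
\]
are complex bilinear. They are skew-symmetric, since $T_l(t,Js)=T_l(J^2s,Jt)=-T_l(s,Jt)$. They also satisfy $\omega_l(Js,Jt)=\overline{\omega_l(s,t)}$. Hence
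\[
X=\{\Pi\in G:\ \omega_l|_\Pi=0\text{ for }l=0,\dots,k-1\}
\]
is a $\mathbb Z_2$-invariant algebraic subset of $G$. It may be singular. For a $\mathbb Z_2$-space $Y$, put $\widehat Y=(Y\times\mathbb S^\infty)/\mathbb Z_2$, where the action on $\mathbb S^\infty$ is antipodal.

\begin{lemma}\label{lefschetz}
The restriction map $H^q(\widehat G)\to H^q(\widehat X)$ is injective for $q\le3k$.
\end{lemma}
\begin{proof}
This is the usual proof of the Lefschetz hyperplane theorem. The complement $G\setminus X$ is the union of the $k$ sets $U_l=\{\Pi:\omega_l|_\Pi\neq0\}$. In the Pl\"ucker embedding, $\omega_l$ is a linear form. So each $U_l$, and each intersection of several of them, is either empty or a smooth affine variety of complex dimension $4k$. By the theorem of Andreotti and Frankel \cite{AF}, a smooth affine variety has no homology in degrees above its complex dimension. Induction on $r$ with the Mayer--Vietoris sequence shows that a union of $r$ such intersections has no homology in degrees above $4k+r-1$. Therefore
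\[
H_q(G\setminus X)=0\qquad\text{for }q\ge5k .
\]
The pair $(G,X)$ is triangulable, and $G$ is a closed manifold of real dimension $8k$. By duality,
\[
H^q(G,X)\cong H_{8k-q}(G\setminus X)=0\qquad\text{for }q\le3k .
\]
The pair $(\widehat G,\widehat X)$ fibres over $\mathbb RP^\infty$ with fibre $(G,X)$. Its Serre spectral sequence now gives $H^q(\widehat G,\widehat X)=0$ for $q\le3k$. The lemma follows from the exact sequence of the pair.
\end{proof}

\subsection{An equivariant characteristic class}
\begin{proof}[Proof of theorem \ref{radon}]
Let $\mathcal E\to G$ be the real vector bundle of rank $3$ whose fibre at $\Pi$ is the space of Hermitian forms on $\Pi$ modulo the multiples of $T_0|_\Pi$. To a Hermitian form $A$ on $\Pi$ we associate the Hermitian form
\[
A^J(s,t)=A(Jt,Js)
\]
on $J\Pi$. We have $(A^J)^J=A$ and $(T_l|_\Pi)^J=T_l|_{J\Pi}$. Thus $\mathcal E$ is a $\mathbb Z_2$-equivariant bundle, and the restrictions of $T_1,\dots,T_{k-1}$ define an equivariant section $\xi$ of $\mathcal E^{\oplus(k-1)}$. Let
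\[
\varepsilon\in H^{3k-3}(\widehat G)
\]
be the top Stiefel--Whitney class of the induced bundle over $\widehat G$. For $k=1$ this means $\varepsilon=1$.

We claim that $\varepsilon\neq0$. Take $v\in H$ with $T_0(v,v)=1$. The plane $\Pi_0$ spanned by $v$ and $Jv$ is a fixed point of the action, and $v,Jv$ is a $T_0$-orthonormal basis of it. For a Hermitian form $A$ on $\Pi_0$,
\[
A^J(v,v)=A(Jv,Jv),\quad A^J(Jv,Jv)=A(v,v),\quad A^J(v,Jv)=-A(v,Jv).
\]
So $A+A^J$ is a multiple of $T_0|_{\Pi_0}$, and the involution acts on $\mathcal E_{\Pi_0}$ by $-1$. Over $\widehat{\{\Pi_0\}}=\mathbb RP^\infty$, our bundle is therefore the sum of $3k-3$ copies of the tautological line bundle. Its top Stiefel--Whitney class is nonzero, which proves the claim.

By lemma \ref{lefschetz}, the restriction of $\varepsilon$ to $\widehat X$ is nonzero. In particular $X$ is not empty. The top Stiefel--Whitney class of a bundle with a nowhere vanishing section is zero, so $\xi$ vanishes at some $\Pi\in X$. On this plane every $\omega_l$ vanishes and every $T_l$ is a multiple of $T_0$. Any $T_0$-orthonormal basis $s,t$ of $\Pi$ satisfies \eqref{cond}.
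\end{proof}

\section{Suprema and ranks of the eigenvalues}

\subsection{The upper bound}
\begin{prop}\label{key}
Let $k\ge1$ and let $L$ be a quaternionic line bundle with $\dim_{\mathbb C} H^0(\Sigma,L)\ge2k+2$. Suppose that $\int_MV\,dv_g=4\pi\deg L$, and give $L$ a metric adapted to $V$. Then $\mu_k(V)\le0$. If $\mu_k(V)=0$, there are $s_1,\dots,s_4\in H^0(\Sigma,L)$ with $\sum_a|s_a|^2\equiv1$.
\end{prop}
\begin{proof}
Let $\phi_0,\dots,\phi_{k-1}$ be real orthonormal eigenfunctions of $\Delta-V$ on $M$ for $\mu_0,\dots,\mu_{k-1}$, with $\phi_0>0$. On $H=H^0(\Sigma,L)$ consider the Hermitian forms
\[
T_l(s,t)=\int_\Sigma\phi_l\,\langle s,t\rangle\,dv_g .
\]
They are quaternionic by \eqref{Jsym}, and $T_0$ is positive definite. Take $s,t$ given by theorem \ref{radon}, and define $\rho$ and $u$ by \eqref{test}. Using \eqref{Jsym} once more, we find
\begin{gather*}
\int_M\phi_lu_1\,dv_g=T_l(s,s)-T_l(t,t)=0,\\
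\int_M\phi_l(u_2+\ii u_3)\,dv_g=2T_l(s,t)=0,\qquad
\int_M\phi_l(u_4+\ii u_5)\,dv_g=2T_l(s,Jt)=0 .
\end{gather*}
So each component of $u$ is orthogonal to $\phi_0,\dots,\phi_{k-1}$. We add the five Rayleigh inequalities and apply proposition \ref{energy}:
\[
\mu_k(V)\int_M\rho^2\,dv_g\le\int_M\bigl(|\nabla u|^2-V|u|^2\bigr)dv_g\le-2\int_M|\nabla\rho|^2\,dv_g .
\]
Since $\rho\not\equiv0$, we get $\mu_k(V)\le0$. If $\mu_k(V)=0$, then $\rho$ is a positive constant, and we divide $s,Js,t,Jt$ by $\sqrt\rho$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm4}]
Let $d=2k+2-\chi(M)$. The left side of the inequality does not change when a constant is added to $V$. So we may assume that
\[
\int_MV\,dv_g=4\pi d=8\pi(k+1)-4\pi\chi(M),
\]
and we must show that $\mu_k(V)\le0$. Lemmas \ref{exist} and \ref{metric} give a quaternionic line bundle $L$ of degree $d$ with an adapted metric. By \eqref{RR} we have $\dim H^0(\Sigma,L)\ge2k+2$, so proposition \ref{key} applies.

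Now suppose that $\chi(M)\le0$ and $\mu_k(V)=0$. There is a nonzero harmonic $1$-form $\beta$ on $M$. Let $\alpha$ be the Hodge star of its lift to $\Sigma$. This is a harmonic form with $\sigma^*\alpha=-\alpha$. After rescaling $\beta$, we may assume that on some component $\Sigma_0$ of $\Sigma$ the form $\alpha$ has a period outside $2\pi\mathbb Z$.

Define a second holomorphic structure $L'$ on the smooth bundle $L$. Its local holomorphic sections are $e^{-\ii\psi}s$, where $s$ is holomorphic for $L$ and $\psi$ is a local real primitive of $\alpha$. Since $-\psi\circ\sigma$ is again a local primitive of $\alpha$, the bundle $L'$ is quaternionic with the same $j$. It has degree $d$, and the same Hermitian metric is adapted to $V$. Proposition \ref{key} gives $s_a\in H^0(\Sigma,L)$ and $s'_a\in H^0(\Sigma,L')$ with
\[
\sum_{a=1}^4|s_a|^2=\sum_{a=1}^4|s_a'|^2=1 .
\]

We conclude by Calabi's polarization argument \cite{Cal}. On the universal cover of $\Sigma_0$ choose a global primitive $\psi$ of $\alpha$. There $s_a$ and $t_a=e^{\ii\psi}s'_a$ are holomorphic sections of the pull-back of $L$. Let $f_a$ and $b_a$ be their coefficients in a holomorphic frame over a disc. Then $\sum|f_a|^2=\sum|b_a|^2>0$, and comparing Taylor coefficients gives
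\[
\sum_af_a(z)\overline{f_a(w)}=\sum_ab_a(z)\overline{b_a(w)} .
\]
Fix $w$. By analytic continuation,
\[
\sum_a\overline{f_a(w)}\,s_a=\sum_a\overline{b_a(w)}\,t_a
\]
on the whole cover, and this section is nonzero at $w$. The left side is invariant under deck transformations. The right side is multiplied by $\exp(\ii\oint\alpha)$. Hence all periods of $\alpha$ on $\Sigma_0$ lie in $2\pi\mathbb Z$, a contradiction.
\end{proof}

Theorem \ref{thm1} is the case $V=0$ of theorem \ref{thm4}.

\smallskip
\noindent{\bf Remark.} Let $M$ be orientable of genus $\gamma$, and let $L_0\to M$ be a holomorphic line bundle with $\dim H^0(M,L_0)\ge k+1$. Then $L_0$ and its conjugate form a quaternionic line bundle over $\Sigma$. Proposition \ref{key} with a constant potential gives $\Lambda_k(M,g)\le8\pi\deg L_0$. By the Brill--Noether existence theorem \cite[Chapter V]{ACGH}, such an $L_0$ exists in degree $d_0$ whenever $\gamma\ge(k+1)(\gamma-d_0+k)$. Therefore
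\[
\Lambda_k(M,g)\le8\pi\left(k+\gamma-\left\lfloor\frac{\gamma}{k+1}\right\rfloor\right).
\]
For $k=1$ this is the Yang--Yau bound $8\pi\lfloor(\gamma+3)/2\rfloor$ (see \cite{YY}, \cite{K21}).

\subsection{The lower bound}
The following gluing lemma is well known (compare \cite{CE}, \cite{K13}).

\begin{lemma}\label{glue}
Let $(M_1,g_1),\dots,(M_k,g_k)$ be closed connected surfaces with $\lambda_1=1$, and let $M$ be their connected sum. Then $\sup_g\Lambda_k(M,g)\ge\sum_a\Area(M_a,g_a)$.
\end{lemma}
\begin{proof}
The disjoint union has $\lambda_0=\dots=\lambda_{k-1}=0$ and $\lambda_k=1$. Remove from it $2(k-1)$ discs of radius $\epsilon$, so that $M$ is obtained from the remaining surface $\Omega$ by attaching $k-1$ cylinders. As $\epsilon\to0$, the Neumann eigenvalues of $\Omega$ converge to the eigenvalues of the disjoint union (\cite{RT}). So the Neumann eigenvalue $\nu_k$, numbered from zero, tends to $1$.

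Fix a small $\epsilon$ and extend the metric of $\Omega$ to a smooth metric $g$ on $M$. Take smooth functions $0<f_n\le1$, equal to $1$ on $\Omega$ and tending pointwise to $0$ on $M\setminus\Omega$. The energy $D(v)=\int_M|\nabla v|^2dv_g$ is the same for $g$ and $f_ng$. The H\"older, Sobolev and Poincar\'e inequalities give
\[
\int_{M\setminus\Omega}f_nv^2\,dv_g\le\|f_n\|_{L^2(M\setminus\Omega)}\|v\|^2_{L^4(M)}\le\delta_n\Bigl(D(v)+\int_\Omega v^2\,dv_g\Bigr),
\]
where $\delta_n\to0$ does not depend on $v$. If $v|_\Omega$ is orthogonal to the first $k$ Neumann eigenfunctions, then $\int_\Omega v^2\,dv_g\le D(v)/\nu_k$. By the max-min principle, $\liminf_n\lambda_k(M,f_ng)\ge\nu_k$. Since $\Area(M,f_ng)\ge\Area(\Omega)$, it remains to let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm2}]
Since $\chi(N_h)=2-h$, theorem \ref{thm1} gives $\Lambda_k\le8\pi k+4\pi h$, with strict inequality if $h\ge2$. When $\lambda_1=1$, the round projective plane has area $12\pi$ and the round sphere has area $8\pi$. Lemma \ref{glue} for $h$ projective planes and $k-h$ spheres gives the lower bound
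\[
12\pi h+8\pi(k-h)=8\pi k+4\pi h.\qedhere
\]
\end{proof}

\begin{proof}[Proof of corollary \ref{cor1}]
The upper bound is theorem \ref{thm1}. For the lower bound apply lemma \ref{glue} to $\gamma$ flat equilateral tori and $k-\gamma$ round spheres. The difference of the two bounds is $(16\pi-8\pi^2/\sqrt3)\gamma<4.68\,\gamma$.
\end{proof}

\subsection{Minimal surfaces}
\begin{proof}[Proof of theorem \ref{thm3}]
For the induced metric $\Lambda_k=2\Area(M)$, so the first inequality is \eqref{main}. If $\chi(M)=0$, strictness gives $\Area(M)/4\pi<k+1$, which is \eqref{rank}.

The Klein bottle $\tilde\tau_{3,1}$ has rank $1$ and area $6\pi E(2\sqrt2/3)>4\pi$. The Clifford torus has rank $1$ and area $2\pi^2>4\pi$. For coprime $p,q$ with $1/2<p/q<\sqrt2/2$, the Otsuki torus $O_{p/q}$ has rank $2p-1$ by \cite{P13}, and area at least $4\pi q$ by \cite[Corollary 1]{K13}. Take $q=2p-1$ with $p\ge2$. In all these examples $k\le\Area/4\pi$, so \eqref{rank} is an equality.
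\end{proof}

\begin{proof}[Proof of corollary \ref{cor2}]
Let $g$ be the metric induced from $\mathbb S^3$, $K$ its curvature and $B$ the second fundamental form. By \cite[\S11]{Law}, the bipolar immersion is minimal and induces the metric $(2-K)g$. Its rank is therefore the number of negative eigenvalues of
\[
\Delta_g-2(2-K)=\Delta_g-2-|B|^2,
\]
which is the Jacobi operator of $M$ in $\mathbb S^3$. Its area is $2A-2\pi\chi(M)$ by the Gauss--Bonnet formula. Theorem \ref{thm3} now gives the bound $A/2\pi-1$.
\end{proof}

\section{Comparison with other methods}

\subsection{Earlier approaches}
Using the coordinates of a map to a sphere as test functions goes back to Hersch \cite{He}, Yang and Yau \cite{YY}, and Li and Yau \cite{LY}. Hermitian products of holomorphic sections were used for $\lambda_1$ by Bourguignon, Li and Yau \cite{BLY}. In these works orthogonality to the constants is obtained from an automorphism of the target. The bound for $\Lambda_2(\mathbb T^2,g)$ in \cite{Pi} gains one more orthogonality condition by folding the target along a cap.

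The proofs for all $k$ on $\mathbb S^2$ and $\mathbb RP^2$ in \cite{KNPP} and \cite{K21} are of a different kind. They combine the existence theory of maximal metrics with the twistor description of harmonic two-spheres. The twistor projection $\mathbb CP^3\to\mathbb S^4$ entered minimal surface theory in the work of Bryant \cite{Br}. Here it only serves to produce test functions, and these need not come from harmonic maps. This is why the argument applies to every topological type.

For orientable surfaces one may replace theorem \ref{radon} by Liu's theorem \cite{Liu} and use maps to $\mathbb S^2$. The quaternionic version is what gives the sharp constant on non-orientable surfaces. Already for $k=1$, our bound $4\pi(h+2)$ on $N_h$ is asymptotically half of the bound $16\pi\lfloor(h+2)/2\rfloor$ of \cite{K16}.

Colbois and El Soufi \cite{CE} showed that the supremum of $\Lambda_k$ in any conformal class is at least $8\pi k$. By theorem \ref{thm1} it equals $8\pi k+O(1)$ as $k\to\infty$, uniformly in the class. Theorem \ref{thm4} also shows that $\Delta-V$ has at least
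\[
\frac1{8\pi}\int_MV\,dv_g+\frac{\chi(M)}2-1
\]
negative eigenvalues. Bounds of this type with non-sharp constants go back to Grigor'yan, Netrusov and Yau \cite{GNY}. The lower bound of \cite{CE} shows that $1/8\pi$ cannot be increased on any surface.

\subsection{The remaining cases}
Theorem \ref{thm2} does not cover $N_h$ with $k<h$. Some restriction is necessary, since $\sup\Lambda_1(\mathbb K,g)<16\pi$. On the torus, \eqref{main} is not optimal for $k=1,2$, by (3) in section 1.1. For $k\ge3$ we have proved only that
\[
\frac{8\pi^2}{\sqrt3}-8\pi\ \le\ \sup_g\Lambda_k(\mathbb T^2,g)-8\pi k\ \le\ 8\pi ,
\]
and the conjecture of \cite{KLO} is that the first inequality is an equality.

\end{document}
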